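\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{plain}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{thmABC}{Theorem}
\renewcommand{\thethmABC}{\Alph{thmABC}}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\Zhat}{\widehat{\mathbb Z}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Ec}{\mathcal E}
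\newcommand{\seck}[1]{\mathscr S_{\pi_1(#1/k)}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\Conf}{Conf}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title[The section conjecture in rank one]{The section conjecture for punctured elliptic curves of rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We deduce Grothendieck's section conjecture for once-punctured elliptic curves over $\bQ$ of analytic rank at most one from the recently announced $p$-adic section conjecture and $p$-adic Schanuel conjecture. These curves account for a majority of all elliptic curves over $\bQ$. The result extends to number fields without CM subfields, to all curves dominating such a curve, and to configuration spaces. The central step is unconditional: in rank one, a non-cuspidal Selmer section meets the puncture at only finitely many primes.
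\end{abstract}

\maketitle

\section{Introduction}

Let $U$ be a hyperbolic curve over a number field $k$. According to Grothendieck's \emph{section conjecture} \cite{Gro83}, a section of $\pi_1(U)\to G_k$ is induced by a rational point of $U$ unless it is cuspidal. A proof of the $p$-adic analogue was recently announced \cite{OAI26a}. It attaches to each section a point $x_v$ of the compactified curve over every completion $k_v$, and the problem becomes to show that these local points come from a single global one.

Stoll \cite{Sto07} solved this problem for curves with a nonconstant map to an abelian variety of rank zero with finite Tate--Shafarevich group. His method, finite abelian descent, also lies behind the recent results for modular curves \cite{OAI26a} and Fermat curves \cite{Fer26}. In this paper, we treat punctured elliptic curves of rank one. Such a curve has no nonconstant units, and abelian descent only confines the local points to the uncountable group $E(k)\otimes\Zhat$.

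We use two results announced by OpenAI in 2026: the $p$-adic section conjecture and the $p$-adic Schanuel conjecture, stated below as Theorems \ref{thm:local} and \ref{thm:schanuel}. To our knowledge neither has been refereed, and we have not checked their proofs. A reader may prefer to regard them as hypotheses. Theorem \ref{A} uses both, Theorem \ref{B} uses neither, and Theorem \ref{C} uses only the second.

\begin{thmABC}[Theorem \ref{thm:main}]\label{A}
Let $k$ be a number field with no CM subfield, for instance one with a real place. Let $E/k$ be an elliptic curve of rank at most one with $\Sha(E/k)$ finite. Then the section conjecture holds for $E\setminus\{O\}$, and for every curve over $k$ with a nonconstant morphism to $E\setminus\{O\}$.
\end{thmABC}

Over $\bQ$, the hypotheses hold for all curves of analytic rank at most one. By \cite{BSZ14}, these make up more than $66\%$ of all elliptic curves (Corollary \ref{cor:majority}), and they are expected to have density one. Using the cuspidal data of Carlson and Corwin \cite{CC26}, we also obtain the section conjecture for the configuration spaces of these curves, and hence for varieties of every dimension (Corollary \ref{cor:conf}).

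The proof has two parts. A section which has local points $x_v$ is called \emph{Selmer}. We call it \emph{adelic} if no $x_v$ is a cusp and almost all $x_v$ are integral on $U$. That a non-cuspidal section should be adelic is a basic difficulty in the subject. It enters as a hypothesis in the work of Hoshi \cite{Hos14} and Stix \cite{Sti15} on the birational section conjecture. For birationally liftable non-cuspidal sections, Stix shows that the non-integral places have density zero. In our setting there are only finitely many.

\begin{thmABC}[Theorem \ref{thm:adelic}]\label{B}
Let $k$ and $E$ be as in Theorem \ref{A}. Then every Selmer section of $E\setminus\{O\}$ is cuspidal or adelic.
\end{thmABC}

In rank one, a section which is neither cuspidal nor adelic can be divided on $E$ by infinitely many integers. We show that infinitely many of the resulting sections lift to one fixed proper curve of genus at least two. This contradicts the finiteness theorem of Betts and Stix \cite{BS25}.

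\begin{thmABC}[Theorem \ref{thm:rational}]\label{C}
Let $U$ be an affine hyperbolic curve of genus at most one over any number field. Then every adelic section of $U$ comes from a rational point.
\end{thmABC}

The closest earlier results to Theorem \ref{C} that we know are Stix's theorem on birationally adelic sections over totally real and imaginary quadratic fields \cite{Sti15}, and the treatment of the thrice-punctured line over $\bZ[1/2]$ in \cite{BKL23}. The $p$-adic Schanuel conjecture was applied to $p$-adic solutions of exponential Diophantine equations in \cite{BLN22}. For punctured elliptic curves of rank one, Kim \cite{Kim10} constructed $p$-adic equations satisfied by the integral points, but such equations do not by themselves show that a solution is algebraic.

We do not prove the section conjecture for elliptic curves of higher rank, or for any new proper curve. By Theorem \ref{C}, what remains in higher rank is exactly the conclusion of Theorem \ref{B}.

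\subsection{Notation and Conventions}
All fields have characteristic zero, except for residue fields. We fix an algebraic closure $k^s$ of $k$, and put $G_k=\Gal(k^s/k)$ and $U^s=U\times_k k^s$. Curves are smooth and geometrically connected. As in \cite{CC26}, the set of $\pi_1(U^s)$-conjugacy classes of sections is $\seck{U}$, and $\kappa\colon U(k)\to\seck{U}$ is the Kummer map. The letters $v$ and $w$ denote finite places, as well as their normalized valuations. The rank of an abelian group $H$ is $\dim_\bQ H\otimes\bQ$.

\section{Background on the Section Conjecture}\label{sec:background}

Let $U/k$ be a curve with smooth compactification $X$, and let $\widetilde X$ be the normalization of $X$ in the universal pro-\'etale cover of $U$.

\begin{definition}
A section $s\in\seck{U}$ is \emph{centered at} $x\in X(k)$ if $s(G_k)$ fixes a point of $\widetilde X$ above $x$.
\end{definition}

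For $x\in U(k)$ this says that $s=\kappa(x)$. For a cusp $x$, it says that $s$ belongs to the packet of cuspidal sections at $x$; see \cite[Chapter 18]{Sti13}.

\begin{conjecture}[Grothendieck \cite{Gro83}]\label{conj}
Every section of a hyperbolic curve over a number field $k$ is centered at a unique point of $X(k)$.
\end{conjecture}

The following facts are immediate from the definition, and we use them without comment. A centered section remains centered after extending the base field. Its image under a nonconstant map of curves is centered at the image of the center. Any lift of it to a geometrically connected finite \'etale cover is centered at a point above the center.

Suppose that $U$ is hyperbolic, and fix a section $s$. Choose characteristic open subgroups $\Delta_1\supset\Delta_2\supset\cdots$ of $\pi_1(U^s)$ with trivial intersection. The groups $\Delta_i\,s(G_k)$ define a tower of finite \'etale covers $U_i\to U$, to which $s$ lifts compatibly. We may assume that their compactifications $X_i$ have genus at least two. We write $s_i\in\seck{X_i}$ for the induced sections.

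Over a number field or a finite extension of $\bQ_p$, the Kummer map of $X_1$ is injective \cite[Chapter 7]{Sti13}. Over these fields, $s$ therefore has at most one center.

\begin{lemma}\label{lemma:tower}
If $\varprojlim X_i(k)$ is nonempty, then $s$ is centered.
\end{lemma}

\begin{proof}
We have $\widetilde X=(\varprojlim X_i)\times_k k^s$, and $s(G_k)$ acts through the second factor. A $k$-point of $\varprojlim X_i$ has a unique preimage in $\widetilde X$, which is thus fixed.
\end{proof}

\subsection{The Two Announced Theorems}

\begin{theorem}[announced in \cite{OAI26a}]\label{thm:local}
For a proper curve of genus at least two over a finite extension of $\bQ_p$, the Kummer map is bijective.
\end{theorem}

\begin{theorem}[announced in \cite{OAI26b}]\label{thm:schanuel}
Let $p$ be a prime. If $z_1,\dots,z_n\in\bC_p$ are linearly independent over $\bQ$ and satisfy $|z_j|<p^{-1/(p-1)}$, then
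\[
\trdeg\bQ(z_1,\dots,z_n,\exp z_1,\dots,\exp z_n)\geq n .
\]
\end{theorem}

The second statement is the usual form of the $p$-adic Schanuel conjecture; cf.\ \cite[Conjecture 3.10]{EV26}. Every element of $\Oc_{\bC_p}^\times$ has a power in the image of $\exp$, and the kernel of $\log$ on $\Oc_{\bC_p}^\times$ consists of the roots of unity. Hence every finitely generated subgroup $H\subset\Oc_{\bC_p}^\times$ satisfies
\begin{equation}\label{eq:schanuel}
\rank H\leq\trdeg\bQ(H,\log H).
\end{equation}

\subsection{Selmer Sections}
From now on, $k$ is a number field.

\begin{definition}
A section $s$ of a hyperbolic curve $U/k$ is \emph{Selmer} if, for every finite place $v$, its restriction to $G_{k_v}$ is centered at a point $x_v\in X(k_v)$. We call the $x_v$ the \emph{local points} of $s$. A Selmer section is \emph{adelic} if all $x_v$ lie in $U(k_v)$, and almost all are integral on a fixed model of $U$.
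\end{definition}

For proper hyperbolic curves, a section always comes from a point over each archimedean completion, by the real section conjecture \cite[Chapter 16]{Sti13}. So for these curves our definition agrees with the one that includes the infinite places.

\begin{lemma}\label{lemma:selmer}
Theorem \ref{thm:local} implies that every section of a hyperbolic curve over $k$ is Selmer.
\end{lemma}

\begin{proof}
Over $k_v$, the section $s_i$ comes from a unique point of $X_i(k_v)$. These points are compatible by uniqueness, so Lemma \ref{lemma:tower} applies.
\end{proof}

We need two published results on proper curves.

\begin{theorem}[Betts--Stix \cite{BS25}]\label{thm:BS}
Suppose that $k$ has no CM subfield, and let $C/k$ be a proper curve of genus at least two. For every finite place $v$, only finitely many points of $C(k_v)$ are local points of Selmer sections of $C$.
\end{theorem}

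\begin{theorem}[{Stoll \cite[Theorem 8.2]{Sto07}}]\label{thm:stoll}
Let $C/k$ be a proper curve of positive genus and $Z\subset C$ a finite subscheme. Suppose that an adelic point of $C$ survives all finite abelian descent obstructions, and that its components at the finite places lie in $Z$. Then these components all equal one point of $Z(k)$.
\end{theorem}

\begin{lemma}\label{lemma:finite}
Let $s$ be a Selmer section of a hyperbolic curve $U/k$. If all its local points lie in one finite subscheme of $X$, then $s$ is centered.
\end{lemma}

\begin{proof}
Each $s_i$ is Selmer, and its local points lie in a finite subscheme of $X_i$. The corresponding adelic point survives every torsor under a finite group scheme, since it lifts to the twist of the torsor by its pullback along $s_i$. By Theorem \ref{thm:stoll}, the local points of $s_i$ all equal one point $x_i\in X_i(k)$. The $x_i$ are compatible, so Lemma \ref{lemma:tower} applies.
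\end{proof}

\section{Integrality of Sections in Rank One}\label{sec:integrality}

In this section, $E/k$ is an elliptic curve and $U=E\setminus\{O\}$. We make no use of Theorems \ref{thm:local} and \ref{thm:schanuel}.

\begin{theorem}\label{thm:adelic}
Suppose that $k$ has no CM subfield, that $E(k)$ has rank at most one, and that $\Sha(E/k)$ is finite. Then every Selmer section of $U$ is cuspidal or adelic.
\end{theorem}

\subsection{Preliminaries on Kummer Classes}
Let $t$ be a section of a curve $W/k$. A unit $g\in\Oc(W)^\times$ is a map to $\mathbb G_m$, so it gives a class
\[
g(t)\in H^1(k,\Zhat(1))=\varprojlim_n k^\times/k^{\times n}.
\]
This class is multiplicative in $g$, functorial in $W$, and compatible with localization. It has valuations $w(g(t))\in\Zhat$. For each fixed $n$, we have $w(g(t))\in n\Zhat$ for all but finitely many $w$.

The next lemma applies whether or not the local point is a cusp.

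\begin{lemma}\label{lemma:valuation}
Let $W\subset U$ be a nonempty open subset, $t$ a Selmer section of $W$, and $g\in\Oc(W)^\times$. Let $w$ be a place at which $E$ has a smooth proper model $\Ec/\Oc_w$. Let $x$ be the local point of $t$ at $w$, and $\bar x$ its reduction. If the divisor of $g$ on $\Ec$ is divisible by $n$ near $\bar x$, then $w(g(t))\in n\Zhat$.
\end{lemma}

\begin{proof}
The local ring of $\Ec$ at $\bar x$ is factorial. So $g=g_0g_1^n$, where $g_0$ is a unit of this ring and $g_1$ is a rational function. The $\mu_n$-torsor $z^n=g$ on $W_{k_w}$ therefore extends to $W_{k_w}\cup\{x\}$, with fiber $z^n=g_0(x)$ above $x$. On this larger curve, the local section induced by $t$ is $\kappa(x)$. Thus $g(t)=g_0(x)$ in $k_w^\times/k_w^{\times n}$, and $g_0(x)\in\Oc_w^\times$.
\end{proof}

\subsection{Dividing a Section}
A section $s$ of $U$ induces a section of $E$. Taking $\kappa(O)$ as base point, we regard the latter as a class $\xi(s)\in H^1(k,TE)$, where $TE=\varprojlim E[m]$. Put $U_m=E\setminus E[m]$, and let $D(s)$ be the set of integers $m\geq1$ such that $s$ lifts along $[m]\colon U_m\to U$. Equivalently, $m\in D(s)$ if and only if $\xi(s)$ vanishes in $H^1(k,E[m])$. In particular, $D(s)$ is closed under divisors and least common multiples.

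The following proposition needs no hypothesis on the rank or on $\Sha$.

\begin{proposition}\label{prop:divide}
Suppose that $k$ has no CM subfield. Let $s$ be a Selmer section of $U$ whose local point $x_v\in E(k_v)$ has infinite order for some $v$. Then $D(s)$ is finite.
\end{proposition}

\begin{proof}
Fix a Weierstrass equation for $E$, and let $\wp$ be its first coordinate. For $e\geq3$, let $N_e$ be the number of geometric points of exact order $e$, and put
\[
f_e=\prod_{\pm T}\bigl(\wp-\wp(T)\bigr)\in k[\wp],
\]
where $T$ runs over these points up to sign. This function has simple zeros at the points of order $e$, and a pole of even order $N_e$ at $O$.

Assume that $D(s)$ is infinite. We define a finite set $I$, an integer $d$ and an infinite set $Q$ as follows.
\begin{enumerate}
\item[(a)] If $D(s)$ contains all powers of a prime $\ell$, let $d=\ell^2$, $I=\{d\}$ and $Q=\{\ell^j: j\geq2\}$.
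\item[(b)] Otherwise, $D(s)$ contains infinitely many primes. Let $I$ consist of $[k:\bQ]+1$ odd ones, let $d$ be their product, and let $Q$ be the set of primes in $D(s)$ not dividing $2d$.
\end{enumerate}
For each $q\in Q$, choose a lift $t_q\in\seck{U_{dq}}$ of $s$ along $[dq]$. It is Selmer, and its local points satisfy $dq\cdot x_{q,w}=x_w$. We will bound the ramification of one of the square classes $f_e(t_q)$, $e\in I$, independently of $q$.

The section $u_q=[q]_*t_q$ of $U_d$ is a lift of $s$ along $[d]$, and there are only finitely many such lifts. We can therefore choose a finite set $S$ of places such that
\begin{equation}\label{eq:S}
w(f_e(u_q))\in 2N_e\Zhat\qquad\text{for all } w\notin S,\ e\in I,\ q\in Q.
\end{equation}
Enlarge $S$ so that it contains the places dividing $2d$, and so that the Weierstrass equation defines a smooth model $\Ec$ at each $w\notin S$. At such a place, $f_e$ is a monic polynomial in $\wp$ with integral coefficients. Its divisor on $\Ec$ is thus $\mathcal Z_e-N_e(O)$, where $\mathcal Z_e$ is the finite \'etale subscheme of points of exact order $e$.

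Let $w\notin S$, $e\in I$ and $q\in Q$, and let $\bar x$ be the reduction of $x_{q,w}$. We claim that
\begin{equation}\label{eq:even}
w(f_e(t_q))\in2\Zhat\quad\text{unless $w\mid q$ and $\bar x$ has order $e$.}
\end{equation}
If $\bar x$ does not have order $e$, then the divisor of $f_e$ is even near $\bar x$, and Lemma \ref{lemma:valuation} applies.

Suppose now that $\bar x$ has order $e$ and $w\nmid q$. Then $[q]$ is \'etale on $\Ec$, and $\Ec[dq]$ is \'etale over $\Oc_w$, so $\Ec[dq]$ coincides with $\mathcal Z_e$ near $\bar x$. In case (a) we have $q\bar x=O$, and we put $\nu=-N_e$. In case (b) the point $q\bar x$ has order $e$, and we put $\nu=1$. In both cases, the divisor of $f_e\circ[q]$ near $\bar x$ is $\nu\mathcal Z_e$. So $(f_e\circ[q])f_e^{-\nu}$ is a unit on $U_{dq}$ whose divisor on $\Ec$ vanishes near $\bar x$. Applying Lemma \ref{lemma:valuation} for all $n$, we find
\[
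w(f_e(u_q))=\nu\cdot w(f_e(t_q)).
\]
Since $\nu$ divides $N_e$ and $\Zhat$ is torsion-free, \eqref{eq:S} gives \eqref{eq:even}.

In case (a), no place outside $S$ divides $q$. In case (b), at most $[k:\bQ]$ places divide $q$, and each of them is an exception in \eqref{eq:even} for at most one $e\in I$. So for every $q\in Q$ there is an $e\in I$ such that $f_e(t_q)$ has even valuation at all $w\notin S$. Only finitely many classes in $k^\times/k^{\times2}$ have this property. After replacing $Q$ by an infinite subset, we may assume that $e$ is independent of $q$, and that all $f_e(t_q)$ have the square class of one element $\delta\in k^\times$.

Let $C\to E$ be the proper double cover $z^2=\delta f_e$. It is branched at $N_e$ points, so $C$ has genus $1+N_e/2\geq2$. Each $t_q$ lifts to the preimage of $U_{dq}$ in $C$. This gives a Selmer section of $C$ whose local point at $v$ lies above $x_{q,v}$. The points $x_{q,v}$ are pairwise distinct, because $dq\cdot x_{q,v}=x_v$ has infinite order. This contradicts Theorem \ref{thm:BS}.
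\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adelic}]
Let $s$ be a Selmer section with local points $x_v$, and put $\xi=\xi(s)$. Consider the Kummer sequence
\[
0\to E(k)\otimes\Zhat\to H^1(k,TE)\to\varprojlim_m H^1(k,E)[m].
\]
The image of $\xi$ in the last group is trivial at every finite place. It is also trivial at the infinite places, where $H^1(-,E)$ is finite. It thus lies in $\varprojlim\Sha(E/k)[m]=0$, so $\xi\in E(k)\otimes\Zhat$. The profinite group $E(k_v)$ injects into $H^1(k_v,TE)$, so $x_v$ is the image of $\xi$ under $E(k)\otimes\Zhat\to E(k_v)$.

If $\xi$ is torsion, then $\xi\in E(k)$ and all $x_v$ equal $\xi$. By Lemma \ref{lemma:finite}, $s$ is cuspidal or comes from a rational point, and in the latter case it is adelic.

Otherwise, write $\xi=aP+T$, where $P\in E(k)$ generates $E(k)$ modulo torsion, $T$ is torsion, and $0\neq a=(a_\ell)\in\Zhat$. Choose $\ell$ with $a_\ell\neq0$ and a place $v\mid\ell$. The logarithm of $x_v$ is $a_\ell\log P\neq0$, so $x_v$ has infinite order. By Proposition \ref{prop:divide}, $\xi$ is divisible by only finitely many integers.

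We claim that $\Zhat\xi$ contains a nonzero point $R\in E(k)$. Suppose first that $a_\ell=0$ for some $\ell$. Then the $\ell$-component of $\xi$ is a torsion point of $E(k)$. It is nonzero, as $\xi$ is not divisible by all powers of $\ell$, and we take it as $R$. Suppose next that all $a_\ell$ are nonzero. Almost all of them are units, since $\xi$ is divisible by any prime $\ell$ which divides $a_\ell$ and not the order $n$ of $T$. So $na\Zhat=m\Zhat$ for some integer $m\geq1$, and we take $R=mP$.

For every $v$, the point $R$ lies in the closed subgroup of $E(k_v)$ generated by $x_v$. Hence $x_v\neq O$. If $x_v$ reduces to $O$ at a place of good reduction, then so does $R$, and this happens at only finitely many places. Thus $s$ is adelic.
\end{proof}

\section{Adelic Sections Are Rational}\label{sec:rational}

\begin{theorem}\label{thm:rational}
Let $U$ be a hyperbolic curve over a number field $k$. Suppose that some connected finite \'etale cover of $U^s$ has a nonconstant map to $\bP^1\setminus\{0,1,\infty\}$. Then every adelic section of $U$ comes from a point of $U(k)$.
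\end{theorem}

The hypothesis is clear in genus zero. For an affine curve of genus one, take a cusp as origin, pull back by $[2]$, and apply $\wp$. Thus Theorem \ref{thm:rational} contains Theorem \ref{C}. Its proof uses Theorem \ref{thm:schanuel} at every prime, but not Theorem \ref{thm:local}.

\subsection{Limits of Global Units}

\begin{lemma}\label{lemma:idele}
Let $L$ be a number field with class number $h$, and let $z=(z_w)$ be a finite id\`ele of $L$. Suppose that for each $n$ there is a $z_n\in L^\times$ with $z_w/z_n\in L_w^{\times n}$ for all $w$. Then $z^{h^2}=bu$, where $b\in L^\times$ and, for every prime $p$, the component of $u$ in $L\otimes\bQ_p$ lies in the closure of $\Oc_L^\times$.
\end{lemma}

\begin{proof}
Write $z^h=b_0u_0$ with $b_0\in L^\times$ and $u_0$ a unit id\`ele. The element $z_n^h/b_0$ agrees with $u_0$ modulo $n$-th powers at every $w$. It therefore generates the $n$-th power of a fractional ideal. So its $h$-th power is a global unit $\epsilon_n$ times an $n$-th power in $L^\times$. It follows that $u_0^h/\epsilon_n$ is the $n$-th power of a unit id\`ele. Every open subgroup of $(\Oc_L\otimes\bZ_p)^\times$ contains all $n$-th powers for some $n$, so we may take $b=b_0^h$ and $u=u_0^h$.
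\end{proof}

Now let $L\subset\bC_p$ be a Galois number field with group $G$. For $\sigma\in G$, the embedding $L\xrightarrow{\sigma}L\subset\bC_p$ extends to a map $L\otimes\bQ_p\to\bC_p$, which we write as $u\mapsto u_\sigma$. Fix an embedding $\iota\colon L\to\bC$, and let $c\in G$ be the corresponding complex conjugation.

The proof of the next proposition specializes $p$-adic logarithms to real ones. This device comes from the usual deduction of Leopoldt's conjecture from the algebraic independence of logarithms; cf.\ \cite{Jau85}.

\begin{proposition}\label{prop:units}
Let $u_1,\dots,u_m\in L\otimes\bQ_p$ lie in the closure of $\Oc_L^\times$, and let $t$ be the transcendence degree of the field generated by all $u_{j,\sigma}$. Then the elements
\[
u_{j,\sigma}/u_{j,c\sigma}\qquad(1\leq j\leq m,\ \sigma\in G)
\]
generate a subgroup of $\bC_p^\times/\Oc_L^\times$ of rank at most $t$.
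\end{proposition}

\begin{proof}
Let $W=\Oc_L^\times\otimes\bQ$, written additively, with basis $\epsilon_1,\dots,\epsilon_r$. Let $\Lambda$ be the $\bQ$-vector space with basis $e_{j,\sigma}$, and let $\Lambda^-$ be the span of the differences $e_{j,\sigma}-e_{j,c\sigma}$. A $\bQ$-linear map $\mu$ from $W$ to a field $K$ extends $K$-linearly to $W\otimes K$, and defines a pairing
\[
B_\mu\colon\Lambda\times(W\otimes K)^m\to K,\qquad B_\mu\bigl(e_{j,\sigma},(a_1,\dots,a_m)\bigr)=\mu(\sigma a_j).
\]
Here $G$ acts on the factor $W$.

Let $\lambda\colon W\to\bC_p$ be the $p$-adic logarithm. By \eqref{eq:schanuel}, the $\lambda(\epsilon_i)$ are algebraically independent. Let $F$ be the field they generate. The logarithm of $u_j$ is a $\bZ_p$-linear combination of logarithms of global units. So there is an $a\in(W\otimes\bQ_p)^m$ with
\[
B_\lambda(e_{j,\sigma},a)=\log u_{j,\sigma}\qquad\text{for all } j,\sigma.
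\]
Put $\Lambda_0=\{\chi\in\Lambda: B_\lambda(\chi,a)\in\lambda(W)\}$. The rank to be bounded is $\dim(\Lambda_0+\Lambda^-)/\Lambda_0$. For any $\mu$, let $d(\mu)$ be the dimension of the orthogonal complement of $\Lambda_0$ under $B_\mu$.

For $\chi\in\Lambda_0$, the linear form $B_\lambda(\chi,-)$ has coefficients in $F$, and its value at $a$ lies in $F$. Thus $a$ lies on an affine subspace of dimension $d(\lambda)$ defined over $F$, and $\trdeg F(a)\leq r+d(\lambda)$. The group generated by $\Oc_L^\times$ and the $u_{j,\sigma}$ has rank $r+\dim\Lambda/\Lambda_0$, and its logarithms lie in $F(a)$. So \eqref{eq:schanuel} gives
\begin{equation}\label{eq:count}
\dim\Lambda/\Lambda_0\leq t+d(\lambda).
\end{equation}

The matrix of $B_\mu$ on $\Lambda_0\times W^m$ has entries which are fixed rational linear forms in $\mu(\epsilon_1),\dots,\mu(\epsilon_r)$. Its rank is largest when these numbers are algebraically independent. Hence $d(\lambda)\leq d(\mu)$ for every $\mu$.

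Take $\mu=\log|\iota(-)|\colon W\to\bR$. By Dirichlet's unit theorem, $B_\mu$ embeds $(W\otimes\bR)^m$ in the dual of $\Lambda\otimes\bR$. Its image annihilates $\Lambda^-$, since $\mu\circ c=\mu$. Therefore
\[
d(\lambda)\leq d(\mu)\leq\dim\Lambda/(\Lambda_0+\Lambda^-).
\]
Together with \eqref{eq:count}, this proves the proposition.
\end{proof}

\subsection{Two Lemmas on Rational Functions}
For an integer $M\geq5$, put
\[
\Sigma=\{\pm j,\ \pm j\sqrt{-1}: 1\leq j\leq M\},\qquad R_\alpha(x,y)=\frac{x-\alpha}{y-\bar\alpha}\quad(\alpha\in\Sigma),
\]
where the bar is the nontrivial automorphism of $\bQ(\sqrt{-1})$. The first lemma is an elementary analogue of Nevanlinna's results on shared values.

\begin{lemma}\label{lemma:shared}
Let $x,y\notin\Sigma$ be elements of a field containing $\Qbar$, not both algebraic. Then the $R_\alpha(x,y)$ generate a group of rank at least $M-2$ modulo $\Qbar^\times$.
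\end{lemma}

\begin{proof}
By symmetry, we may assume that $x$ is transcendental. If it is transcendental over $\Qbar(y)$, then the $R_\alpha(x,y)$ are independent. Otherwise, $x$ and $y$ are nonconstant functions on a proper curve over $\Qbar$. Call $\alpha$ \emph{shared} if $x-\alpha$ and $y-\bar\alpha$ have the same divisor of zeros.

Suppose that three distinct rational elements $\alpha,\beta,\gamma\in\Sigma$ are shared. Then $(x-\alpha)/(x-\beta)$ and $(y-\alpha)/(y-\beta)$ have the same divisor. They also take the same finite nonzero value at a zero of $x-\gamma$. So they are equal, and $x=y$. In that case, none of the $2M$ imaginary elements of $\Sigma$ is shared. We conclude that there are always at least $2M-2$ elements which are not shared.

For a point $P$ of the curve, define $z_P\in\bQ^\Sigma$ by
\[
z_P(\alpha)=\max\bigl(0,\ord_P(x-\alpha)\bigr)-\max\bigl(0,\ord_P(y-\bar\alpha)\bigr).
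\]
Each $z_P$ has at most two nonzero coordinates, and every $\alpha$ that is not shared lies in the support of some $z_P$. A basis of their span chosen among the $z_P$ thus has at least $M-1$ elements. The pole orders of $x-\alpha$ and $y-\bar\alpha$ do not depend on $\alpha$. So the vector $(\ord_PR_\alpha(x,y))_\alpha$ differs from $z_P$ by a multiple of $(1,\dots,1)$. The matrix $(\ord_PR_\alpha(x,y))_{P,\alpha}$ therefore has rank at least $M-2$.
\end{proof}

\begin{lemma}\label{lemma:laurent}
Let $\Gamma\subset\Qbar^\times$ be a subgroup of finite rank. Only finitely many pairs $(x,y)\in(\Qbar\setminus\Sigma)^2$ satisfy $R_\alpha(x,y)\in\Gamma$ for all $\alpha\in\Sigma$.
\end{lemma}

\begin{proof}
If not, the Zariski closure of these pairs has an irreducible component $Z$ of positive dimension. Let $Y$ be the closure of its image under $(R_\alpha)_\alpha$ in $\mathbb G_m^\Sigma$. Then $Y\cap\Gamma^\Sigma$ is dense in $Y$. By Laurent's theorem \cite{Lau84}, an irreducible subvariety of a torus in which the points of a finite rank subgroup are dense is a translate of a subtorus. Since $\dim Y\leq2$, the functions $R_\alpha|_Z$ generate a group of rank at most $2$ modulo constants. This contradicts Lemma \ref{lemma:shared} at the generic point of $Z$.
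\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rational}]
Let $s$ be an adelic section with local points $x_v$. Put $n=[k:\bQ]$, and define $\Sigma$ with $M=n+4$. By Belyi's theorem \cite{Bel79}, there is a nonconstant map $\bP^1\to\bP^1$ over $\Qbar$ which is branched only above $\{0,1,\infty\}$ and sends $\Sigma\cup\{\infty\}$ into this set. Pulling it back, we obtain a connected finite \'etale cover of $U^s$ with a nonconstant function $y$ such that $y-\alpha$ is a unit for all $\alpha\in\Sigma$.

Choose a number field $L\supset k(\sqrt{-1})$, Galois over $\bQ$ with group $G$, such that this cover has a model $V/L$ on which $y$ is defined and to which $s|_{G_L}$ lifts. A lift $s'$ is again adelic, because $V\to U$ is finite. Let $x'_w$ be its local points. For $\alpha\in\Sigma$, the family $z_\alpha=(y(x'_w)-\alpha)_w$ is a finite id\`ele. It is the localization of the Kummer class $(y-\alpha)(s')$. So Lemma \ref{lemma:idele} gives decompositions
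\[
z_\alpha^N=b_\alpha u_\alpha,
\]
where $N$ is the square of the class number of $L$. Let $\Gamma\subset\Qbar^\times$ be the division group of the group generated by $\Oc_L^\times$ and all conjugates of the $b_\alpha$. It has finite rank.

Fix a prime $p$ and an embedding $\Qbar\subset\bC_p$. The $x'_w$ with $w\mid p$ form a point of $V(L\otimes\bQ_p)$. Each $\sigma\in G$ turns it into a $\bC_p$-valued point of the $\bQ$-scheme $V$, and we let $y_\sigma$ be the value of $y$ there. The image of this point in $U$ depends only on $\sigma|_k$. There are thus at most $n$ images, each with a residue field of transcendence degree at most one. Since $V\to U$ is finite,
\[
t:=\trdeg\bQ(y_\sigma:\sigma\in G)\leq n.
\]
It is important here that the bound is $[k:\bQ]$, and not $[L:\bQ]$, which depends on $M$.

The $p$-components of the $u_\alpha$ satisfy $(y_\sigma-\sigma\alpha)^N=\sigma(b_\alpha)\,u_{\alpha,\sigma}$. So the $u_{\alpha,\sigma}$ also generate a field of transcendence degree $t$, and
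\[
u_{\alpha,\sigma}/u_{\alpha,c\sigma}\equiv R_{\sigma\alpha}(y_\sigma,y_{c\sigma})^N\pmod\Gamma.
\]
Since $\sigma\Sigma=\Sigma$, Proposition \ref{prop:units} shows that for each $\sigma$,
\begin{equation}\label{eq:rank}
\text{the $R_\alpha(y_\sigma,y_{c\sigma})$, $\alpha\in\Sigma$, generate a group of rank at most $t$ modulo $\Gamma$.}
\end{equation}
As $t\leq n<M-2$, Lemma \ref{lemma:shared} implies that every $y_\sigma$ is algebraic. Thus $t=0$, and \eqref{eq:rank} now says that all $R_\alpha(y_\sigma,y_{c\sigma})$ lie in $\Gamma$. By Lemma \ref{lemma:laurent}, the $y_\sigma$ lie in a finite subset of $\Qbar$ that does not depend on $p$.

Let $\Phi$ be a nonzero polynomial over $\bQ$ vanishing on this subset. Since $L\otimes\bQ_p$ injects into $\prod_\sigma\bC_p$, we have $\Phi(y(x'_w))=0$ for all $w\mid p$ and all $p$. So all $x_v$ lie in the image in $U$ of the finite subscheme $\{\Phi(y)=0\}$ of $V$. By Lemma \ref{lemma:finite}, $s$ is centered. Its center equals $x_v$, so it lies in $U(k)$.
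\end{proof}

\begin{remark}
By Harari and Stix \cite{HS12}, an adelic point which survives all finite \'etale descent obstructions is the family of local points of a section. Theorem \ref{thm:rational} therefore implies that, at the finite places, finite descent cuts out exactly the $S$-integral points of $E\setminus\{O\}$. This holds for every elliptic curve over every number field, with no hypothesis on its rank or on $\Sha$.
\end{remark}

\section{The Section Conjecture for Curves and Configuration Spaces}

We now use both Theorem \ref{thm:local} and Theorem \ref{thm:schanuel}.

\begin{theorem}\label{thm:main}
Let $k$ be a number field with no CM subfield, and let $E/k$ be an elliptic curve of rank at most one with $\Sha(E/k)$ finite. Let $V/k$ be a curve with a nonconstant morphism $f\colon V\to E\setminus\{O\}$. Then Conjecture \ref{conj} holds for $V$.
\end{theorem}

\begin{proof}
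The curve $V$ is affine of positive genus, hence hyperbolic. Let $s\in\seck{V}$. It is Selmer by Lemma \ref{lemma:selmer}, and so is $f_*s$. By Theorem \ref{thm:adelic}, the section $f_*s$ is cuspidal or adelic. If it is adelic, then it comes from a rational point, by Theorem \ref{thm:rational}. In both cases, $f_*s$ is centered at some $x\in E(k)$. The local points of $s$ then lie in the fiber above $x$ of the compactification of $f$. By Lemma \ref{lemma:finite}, $s$ is centered. Uniqueness of the center was noted in Section \ref{sec:background}.
\end{proof}

\begin{corollary}\label{cor:majority}
The section conjecture holds for $E\setminus\{O\}$ whenever $E/\bQ$ has analytic rank at most one. When elliptic curves over $\bQ$ are ordered by height, it thus holds for a set of lower density greater than $0.66$.
\end{corollary}

\begin{proof}
By modularity and the theorems of Gross--Zagier and Kolyvagin, such a curve has rank at most one and finite $\Sha$. The density bound for curves of analytic rank at most one is proved in \cite{BSZ14}.
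\end{proof}

Let $\Conf_n(V)$ be the variety of $n$-tuples of distinct points of $V$. Forgetting the points one at a time makes it a hyperbolic polycurve. We write $\mathscr C_n\subset\seck{\Conf_n(V)}$ for the resulting set of cuspidal sections, as defined in \cite[Definition 4.8]{CC26}. Thus $\mathscr C_1$ is the set of cuspidal sections of $V$. For $n>1$, the set $\mathscr C_n$ is the union of the preimage of $\mathscr C_{n-1}$ and the images of the cuspidal sections of the fibers above rational points.

\begin{corollary}\label{cor:conf}
Let $V$ be as in Theorem \ref{thm:main}. For every $n\geq1$, the extended Kummer map
\[
\Conf_n(V)(k)\amalg\mathscr C_n\to\seck{\Conf_n(V)}
\]
is a bijection. In particular, $\mathscr C_n$ does not depend on the order in which the points are forgotten.
\end{corollary}

\begin{proof}
By \cite[Proposition 4.9]{CC26}, injectivity and surjectivity in the section conjecture each pass from the base and the rational fibers of a geometric fibration to its total space, provided that the base is a normal $K(\pi,1)$ and the geometric fibers are $K(\pi,1)$'s. The total space is then a $K(\pi,1)$ as well. We apply this inductively to $\Conf_n(V)\to\Conf_{n-1}(V)$. Its rational fibers are open subsets of $V$, so they satisfy surjectivity by Theorem \ref{thm:main}. They and their finite \'etale covers satisfy injectivity by the uniqueness of centers.
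\end{proof}

\begin{thebibliography}{OAI26b}

\bibitem[Bel79]{Bel79} G.~V. Bely\u{\i}, \emph{On Galois extensions of a maximal cyclotomic field}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{43} (1979), 267--276.

\bibitem[BKL23]{BKL23} L.~A. Betts, T.~Kumpitsch, and M.~L\"udtke, \emph{Chabauty--Kim and the section conjecture for locally geometric sections}, arXiv:2305.09462.

\bibitem[BS25]{BS25} L.~A. Betts and J.~Stix, \emph{Galois sections and $p$-adic period mappings}, Ann. of Math. (2) \textbf{201} (2025), 79--166.

\bibitem[BSZ14]{BSZ14} M.~Bhargava, C.~Skinner, and W.~Zhang, \emph{A majority of elliptic curves over $\bQ$ satisfy the Birch and Swinnerton-Dyer conjecture}, arXiv:1407.1826.

\bibitem[BLN$^+$22]{BLN22} Y.~Bilu, F.~Luca, J.~Nieuwveld, J.~Ouaknine, D.~Purser, and J.~Worrell, \emph{Skolem meets Schanuel}, Mathematical Foundations of Computer Science (MFCS 2022).

\bibitem[CC26]{CC26} M.~Carlson and D.~Corwin, \emph{Cuspidal sections for varieties of arbitrary dimension}, arXiv preprint, November 2026.

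\bibitem[EV26]{EV26} S.~Eterovi\'c and F.~Vermeulen, \emph{Hensel minimality, $p$-adic exponentiation and Tate uniformization}, arXiv:2602.16433.

\bibitem[Fer26]{Fer26} \emph{The section conjecture for projective Fermat curves over the rational numbers}, arXiv:2612.37200.

\bibitem[Gro83]{Gro83} A.~Grothendieck, \emph{Brief an G.~Faltings} (1983), in Geometric Galois Actions 1, London Math. Soc. Lecture Note Ser. 242, Cambridge Univ. Press, 1997, 49--58.

\bibitem[HS12]{HS12} D.~Harari and J.~Stix, \emph{Finite descent obstruction and fundamental groups}, in The Arithmetic of Fundamental Groups (PIA 2010), Springer, 2012, 147--166.

\bibitem[Hos14]{Hos14} Y.~Hoshi, \emph{Conditional results on the birational section conjecture over small number fields}, in Automorphic Forms and Galois Representations 2, London Math. Soc. Lecture Note Ser. 415, Cambridge Univ. Press, 2014.

\bibitem[Jau85]{Jau85} J.-F. Jaulent, \emph{Sur l'ind\'ependance $\ell$-adique de nombres alg\'ebriques}, J. Number Theory \textbf{20} (1985), 149--158.

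\bibitem[Kim10]{Kim10} M.~Kim, \emph{Massey products for elliptic curves of rank 1}, J. Amer. Math. Soc. \textbf{23} (2010), 725--747; appendix and erratum with J.~S. Balakrishnan and K.~S. Kedlaya, ibid. \textbf{24} (2011), 281--291.

\bibitem[Lau84]{Lau84} M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. \textbf{78} (1984), 299--327.

\bibitem[OAI26a]{OAI26a} OpenAI, \emph{The $p$-adic section conjecture}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[OAI26b]{OAI26b} OpenAI, preprint announcing a proof of the $p$-adic Schanuel conjecture, December 2026; cited as reported in \emph{Varying-prime rigidity for $p$-adic exponentials and abelian formal groups}, arXiv:2612.39936.

\bibitem[Sti13]{Sti13} J.~Stix, \emph{Rational Points and Arithmetic of Fundamental Groups}, Lecture Notes in Math. 2054, Springer, 2013.

\bibitem[Sti15]{Sti15} J.~Stix, \emph{On the birational section conjecture with local conditions}, Invent. Math. \textbf{199} (2015), 239--265.

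\bibitem[Sto07]{Sto07} M.~Stoll, \emph{Finite descent obstructions and rational points on curves}, Algebra Number Theory \textbf{1} (2007), 349--391, with the author's errata.

\end{thebibliography}

\end{document}
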